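# Tunnelling in Chaotic Potentials to All Orders in ħ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a trace formula for the splittings of highly excited doublets in a symmetric double well, valid in any dimension and to every order in ħ. Its leading term is the complex-orbit formula of Creagh and Whelan. The potential need only be smooth, the motion in the wells may be regular, mixed or chaotic, and the expansion holds through bifurcations of the real orbit. Splittings of isolated doublets are expressed as matrix elements with an error smaller than any power of ħ times the mean splitting. We deduce a Weyl law for tunnelling with a sharp remainder, a lower bound that needs no hypothesis on the eigenfunctions, and a logarithmic limit on enhancement by scarring.

---

The subject of this letter is the size of tunnelling splittings between highly excited states of a multidimensional double well. When the motion in the wells is chaotic, semiclassical theory supplies no simple formula for the eigenfunctions. Sums of splittings can nevertheless be expressed through classical orbits, as Creagh and Whelan discovered [1]. Their trace formula is a leading-order approximation and comes without an error estimate. We will show that it is the first term of a complete asymptotic expansion, prove that expansion with remainder bounds, and deduce inequalities for individual splittings.

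Complex periodic orbits were applied to one-dimensional splittings by Miller [2]. In more dimensions, Refs. [3] continued wavefunctions under the barrier with semiclassical Green's functions. This led to a formula for each splitting as a matrix element of a Gaussian tunnelling operator [4], and then to homoclinic sums and statistical theories [5] (see [6] for a recent review). These works treat the barrier at leading order and are not rigorous. Higher corrections have been computed in one dimension and for ground states [7]. Rigorous multidimensional asymptotics concern mainly the bottom of the well [8] or widely separated wells [9]. For highly excited states, Martinez obtained the exponential rate under a hypothesis on the size of the eigenfunction near the tunnelling route [10]. To our knowledge, neither a proof of the formula of [1] nor its extension to all orders has been given. We follow the plan of [3,4] and treat real time as Paul and Uribe did for coherent states [11]. The new step is a continuation through the barrier by short-time heat kernels, which controls every order and needs no analyticity or Stokes constants.

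Let $H=-\tfrac12\hbar^2\nabla^2+V$ on $\mathbb R^d$, $d\ge2$. The potential is smooth, bounded below, and invariant under the reflection $R:x_1\mapsto-x_1$. Write $\Sigma=\{x_1=0\}$ and $\Omega=\{x_1<0\}$. Let $I$ be a compact interval of regular values of $V$, lying above $\min V$ and below both $\inf_\Sigma V$ and $\liminf_{|x|\to\infty}V$. The even and odd levels $E_n^\pm$ are the Neumann and Dirichlet eigenvalues of $\Omega$, so $\Delta E_n=E_n^--E_n^+\ge0$. We denote their mean by $E_n$ and the real eigenfunctions, normalised on $\Omega$, by $u_n^\pm$. The Agmon distance and the tunnelling action are

$$
D(x)=\inf\int\sqrt{2(V-E)_+}\,|dx|,\qquad K(E)=2\min_\Sigma D, \tag{1}
$$

where the infimum is over paths from $\{V\le E\}$ to $x$.

Our one dynamical assumption is that, for $E$ in a neighbourhood of $I$, *the shortest path $\gamma$ from the left well to $\Sigma$ is unique and nondegenerate*. This path solves $\ddot\gamma=\nabla V$. It starts from rest at a turning point $q$ and meets $\Sigma$ orthogonally at $z_0$ after a time $\tau_0$. Nondegeneracy means that the neighbouring trajectories, released from rest on the boundary of the well, do not focus for $0<\tau\le\tau_0$, and that their action has a nondegenerate minimum on $\Sigma$ at $z_0$.

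Put $F=\nabla V(q)$ and $Y=F^\perp$. Let $W$ be the complex transverse monodromy matrix for the full imaginary-time crossing from $q$ to $Rq$, followed by $R$. If the real trajectory released from rest at $q$ is periodic, let $T_0$, $S_0$ and $M$ be its primitive period, action and transverse monodromy matrix.

We study the splitting-weighted density of states of [1], with its exponential trend removed and smoothed on the scale $\hbar$:

$$
f_\varphi(E)=\frac1\hbar\sum_{E_n\in I}\Delta E_n\,e^{K(E_n)/\hbar}\,\varphi\Big(\frac{E_n-E}{\hbar}\Big). \tag{2}
$$

Here $\hat\varphi(t)=\int\varphi(s)e^{ist}ds$ is smooth and supported in $[-L,L]$. The main result is that, for $E$ in the interior of $I$ and every $N\ge1$,

$$
f_\varphi(E)=\frac1\pi\sum_{r\in\mathbb Z}e^{irS_0/\hbar}\Big[a_r\,\hat\varphi(rT_0)+\sum_{j=1}^{N-1}\hbar^j\,(A_{rj}\hat\varphi)(rT_0)\Big]+O(\hbar^N), \tag{3}
$$

with

$$
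a_r=\operatorname{Tr}\big(\hat W\hat M^r\big)=\big[(-1)^{d-1}\det(WM^r-\mathbb 1)\big]^{-1/2}. \tag{4}
$$

Only $r=0$ appears if the real trajectory is not periodic. The operators $\hat W>0$ and $\hat M$, constructed below, quantise $W$ and $M$ on $L^2(Y)$, and the trace fixes the branch of the root. The $A_{rj}$ are differential operators in $t$ whose coefficients depend only on derivatives of $V$ along $\gamma$ and the real orbit.

The remainder is locally uniform in $E$ if $L$ is small. It is also locally uniform if the orbit is periodic throughout $I$ with a smooth period. In that case it is at most $C_N\hbar^Ne^{C_NL}\|\hat\varphi\|_{C^k}$ with $k=k(N)$, so $L$ may grow like a small multiple of $\log(1/\hbar)$. The leading term of (3) reproduces Eqs. (6) and (7) of [1], up to their phase convention for the root.

Behind (3) lies a formula for single doublets. Fix $0<\kappa<\tfrac12\min_IK$. Call a set $\mathcal C$ of consecutive doublets a *cluster* if it spans at most $e^{-\kappa/2\hbar}$ in energy and is separated from all other levels by at least $e^{-\kappa/\hbar}$. There are $O(\hbar^{-d})$ levels up to the top of $I$, so the doublets divide into clusters, and an isolated doublet is a cluster by itself. For any energy $E$ of the cluster we will prove

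$$
\sum_{n\in\mathcal C}\Delta E_n=e^{-K(E)/\hbar}\Big[\sum_{n\in\mathcal C}\langle u_n^+,\mathcal T_Eu_n^+\rangle+O(\hbar^\infty)\Big], \tag{5}
$$

where $O(\hbar^\infty)$ means smaller than every power of $\hbar$. After subdividing $I$ if necessary, $\mathcal T_E$ has the kernel

$$
\mathcal T_E(x,x')=(2\pi\hbar)^{-(d-1)/2}\,b(x,x',E,\hbar)\,e^{-\Psi(x,x',E)/\hbar}. \tag{6}
$$

The amplitude $b$ is smooth down to $\hbar=0$ and supported near $(q,q)$. The smooth function $\Psi\ge0$ has a single nondegenerate zero there. Equation (5) extends the matrix element of [4] to all orders.

Three consequences follow. The first is a Weyl law for tunnelling. Uniformly for $E'<E''$ in a compact subinterval of the interior of $I$,

$$
\sum_{E'\le E_n\le E''}\Delta E_n\,e^{K(E_n)/\hbar}=\frac1\pi\int_{E'}^{E''}a_0(E)\,dE+O(\hbar). \tag{7}
$$

Second, there are constants $\Lambda,c>0$ such that every window of length $\Lambda\hbar$ in that subinterval contains a doublet with

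$$
\Delta E_n\ge c\,\hbar^d\,e^{-K(E_n)/\hbar}. \tag{8}
$$

Third, suppose that throughout $I$ the real orbit is periodic with a smooth period and $M$ has an eigenvalue off the unit circle. Then every doublet in the subinterval, however strongly scarred, obeys

$$
\Delta E_n\le \frac{C\hbar}{\log(1/\hbar)}\,e^{-K(E_n)/\hbar}. \tag{9}
$$

These results apply to the potential studied in [1],

$$
V=(x_1^2-1)^4+x_1^2x_2^2, \tag{10}
$$

on any compact subinterval of $0<E<1$. Such energies are regular values, the wells are compact, and $V=1$ on $\Sigma$. Because $V(x_1,x_2)\ge V(x_1,0)$, the unique shortest path runs along the axis. A transverse displacement obeys $\ddot\eta=2x_1^2\eta$ with $\eta(0)=1$ and $\dot\eta(0)=0$. Hence $\eta>0$, and the Hessian $\dot\eta/\eta$ of the action on $\Sigma$ is positive, which is nondegeneracy. The real orbit also lies on the axis and has a smooth period. Its bifurcations were a reason for caution in [1], but (3) is uniform across each of them. The bound (9) holds wherever this orbit is unstable, which according to [1] is for $E>0.236$.

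We begin the proof with the decay of eigenfunctions. Below, $\nu$ denotes an unspecified fixed power. Let $u$ have eigenvalue $\lambda\le E$, and put $\rho=\min(D,C_0)$ with $C_0$ much larger than $K$. Integration by parts gives Agmon's identity [12],

$$
\tfrac12\hbar^2\|\nabla(e^{\rho/\hbar}u)\|^2+\int\big(V-\lambda-\tfrac12|\nabla\rho|^2\big)e^{2\rho/\hbar}u^2\,dx=0 .
$$

The bracket is nonnegative outside the wells and bounded away from zero at large distances, while $\rho=0$ in the wells. With the Poincaré inequality on a large ball, this gives $\|e^{\rho/\hbar}u\|=O(\hbar^{-1})$.

Now change $V$ symmetrically outside a large enough ball, keeping it above $I$ there. By the bound just proved and the min-max principle, the levels move by $O(e^{-C_0/\hbar})$, and the spectral projector of a cluster changes by $O(\hbar^\infty)$. We may therefore assume that $V$ is constant at large distances. Elliptic estimates on balls of radius $\hbar$ then give

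$$
|u|+|\nabla u|\le C\hbar^{-\nu}e^{-\rho/\hbar}, \tag{11}
$$

and the same weighted bound holds in the mean square on $\Sigma$.

Next we reduce the splittings to a flux through $\Sigma$. This is a form of Herring's formula [13], with nearby levels grouped as in the work of Helffer and Sjöstrand [8]. Choose $c$ with $\kappa<c<\tfrac12\min_IK$. Multiply $u_n^+$ by a cutoff that vanishes on $\Sigma$ and equals one outside a thin layer. By (11), the result solves the Dirichlet problem up to $O(e^{-c/\hbar})$. The min-max principle then gives $\Delta E_n=O(\hbar^{-\nu}e^{-c/\hbar})$. The gap around a cluster is much larger than this, so for $n\in\mathcal C$

$$
u_n^+=\sum_{m\in\mathcal C}\mathsf U_{nm}u_m^-+O(\hbar^\infty),\qquad \mathsf U_{nm}=\int_\Omega u_n^+u_m^-\,dx, \tag{12}
$$

in $L^2(\Omega)$. In particular, the square matrix $\mathsf U$ satisfies $\mathsf U^{-1}=\mathsf U^T+O(\hbar^\infty)$. Green's identity gives

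$$
(E_m^--E_n^+)\,\mathsf U_{nm}=\mathsf J_{nm},\qquad \mathsf J_{nm}=-\frac{\hbar^2}{2}\int_\Sigma u_n^+\,\partial_1u_m^-\,dz .
$$

In matrix form, $\mathsf J=\mathsf U\mathsf E^--\mathsf E^+\mathsf U$, where $\mathsf E^\pm$ are the diagonal matrices of levels. Thus $\sum_{\mathcal C}\Delta E_n=\operatorname{Tr}(\mathsf J\mathsf U^{-1})$ exactly. Since $\mathsf J=O(\hbar^{-\nu}e^{-K/\hbar})$ by (11),

$$
\sum_{n\in\mathcal C}\Delta E_n=\sum_{n,m\in\mathcal C}\mathsf J_{nm}\mathsf U_{nm}+O(\hbar^\infty)e^{-K/\hbar}. \tag{13}
$$

To evaluate the flux we express eigenfunctions on $\Sigma$ through their values near $q$. The tool is the kernel $k_\sigma$ of $e^{-\sigma H/\hbar}$, which gives the exact relation

$$
u(z)=e^{\sigma E/\hbar}\int k_\sigma(z,x)\,u(x)\,dx \tag{14}
$$

for an eigenfunction of energy $E$. For small $\sigma$, the action $\int_0^\sigma(\tfrac12|\dot\xi|^2+V)\,ds$ has a unique minimiser $\xi$ between any two points. Its value is $S_\sigma(z,x)=|z-x|^2/2\sigma+O(\sigma)$, and the error is $O(\sigma)$ in $C^2$. Put $\epsilon=\sqrt\hbar$. Shifting the Feynman–Kac integral to $\xi$, as in Schilder's method [14], gives

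$$
k_\sigma=(2\pi\hbar)^{-d/2}B\,e^{-S_\sigma/\hbar},\qquad
B=\sigma^{-d/2}\,\mathbb E\exp\Big(-\frac1{\epsilon^2}\int_0^\sigma\big[V(\xi+\epsilon\beta)-V(\xi)-\epsilon\beta\cdot\nabla V(\xi)\big]ds\Big), \tag{15}
$$

where $\beta$ is a Brownian bridge. The exponent is bounded by $\tfrac12\|V''\|_\infty\int|\beta|^2ds$. For small $\sigma$, the exponential of this bound remains integrable when multiplied by any power of $\sup|\beta|$, so we may differentiate under the expectation. Hence $B$ is smooth in all variables, with derivatives bounded uniformly in $z$ and $x$. It is even in $\epsilon$, and therefore smooth in $\hbar$. At $\hbar=0$ it is the Van Vleck factor $\det(-\partial_z\partial_xS_\sigma)^{1/2}$.

We also need $D$ to be smooth near $\gamma\setminus\{q\}$. A shortest path to a point $z$ near this curve is a trajectory of the inverted potential. Traced backwards, it stays close to $\gamma$, since otherwise a limit of such paths would give a second shortest route to $\Sigma$. It must come to rest near $q$, since otherwise it would turn and re-enter the barrier. It therefore belongs to the nonfocusing family described above. It follows that $D(z)$, the starting point $q(z)$ and the travel time $\tau(z)$ are smooth in $z$ and $E$. Near $z_0$ we use their smooth extensions from $\Omega$.

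We claim that, for $z$ near any point $z_*=\gamma(\tau)$ with $0<\tau<\tau_0$,

$$
u(z)=(2\pi\hbar)^{-d/2}e^{-D(z)/\hbar}\Big[\int g(z,x)\,e^{-\Phi(z,x)/\hbar}u(x)\,dx+O(\hbar^\infty)\Big], \tag{16}
$$

where $g$ and $\Phi$ do not depend on the choice of eigenfunction and have the following properties.

(a) Both are smooth in $(z,x,E)$, and $g$ is smooth in $\hbar\ge0$ and supported in $x$ near $q$. As a function of $x$, $\Phi\ge0$ has a single nondegenerate zero at $q(z)$.

(b) Let $S_\tau$ be the fixed-time action of trajectories near $\gamma$. At $(z_*,q)$, the leading term of $g$ is the Van Vleck factor of $S_\tau$. Moreover, $D+\Phi$ agrees there with $S_\tau-\tau E$ through second order, for all displacements $\delta z$ and all $\delta x\in Y$.

For small $\tau$, use (14) with the position-dependent time $\sigma=\tau(z)$. This gives $\Phi=S_{\tau(z)}(z,x)-\tau(z)E-D(z)$, which is strictly convex in $x$. The trajectory from $z$ reaches $q(z)$ with zero momentum and reduced action $D(z)$. So $\Phi$ and its $x$-gradient vanish there, and points away from $q$ contribute an exponentially small amount. This proves (a). For (b), the Hamilton–Jacobi equation gives

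$$
\partial_\sigma(S_\sigma-\sigma E)=V(x)-E-\tfrac12|\partial_xS_\sigma|^2=F\cdot\delta x+\text{second-order terms}.
$$

When $\delta x\in Y$, replacing $\tau(z)$ by $\tau$ therefore changes the exponent only at third order.

We now advance along $\gamma$ in small steps. Fix a compact piece of $\gamma$ that excludes its ends, and choose $\delta>0$ such that $D$ is smooth within $2\delta$ of it. Suppose that (16) holds near $\gamma(\tau)$, and let $z$ be near $\gamma(\tau+\sigma)$. Apply (14) with integration variable $w$. For small $\sigma$, the region $|w-z|\ge\delta$ is negligible, because $S_\sigma\ge\delta^2/2\sigma-C\sigma$ there. In the remaining ball, (11) bounds the integrand by $C\hbar^{-\nu}e^{-[D(z)+\Theta]/\hbar}$, where

$$
\Theta(z,w)=S_\sigma(z,w)-\sigma E+D(w)-D(z).
$$

The Hessian of $\Theta$ in $w$ is $\sigma^{-1}\mathbb 1+O(1)$, so $\Theta$ is strictly convex. It vanishes with its gradient at the point $w(z)$ lying a time $\sigma$ earlier on the shortest path to $z$. Only a neighbourhood of that point matters, and there we substitute (16) for $u(w)$.

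The new exponent $\Theta(z,w)+\Phi(w,x)$ is nonnegative. Since $q(w(z))=q(z)$, it has a single nondegenerate zero in $(w,x)$, at $(w(z),q(z))$. Laplace's method in $w$, with $(z,x,E)$ as parameters, restores the form (16) and property (a). For $\delta x\in Y$, the leading Gaussian integral is the one that composes the Van Vleck kernels of $S_\sigma$ and $S_\tau$, so (b) is also preserved. The step size is uniform on the chosen piece, and finitely many steps prove the claim. The position-dependent time in the first step is what allows this to work without any convexity assumption on $K(E)$.

One more step reaches the symmetry plane. For $z\in\Sigma$, parity turns (14) into

$$
u^+(z)=2e^{\sigma E/\hbar}\int_\Omega k_\sigma u^+dw,\qquad
\partial_1u^-(z)=2e^{\sigma E/\hbar}\int_\Omega(\partial_{z_1}k_\sigma)\,u^-dw .
$$

Repeating the argument shows that, near $z_0$, both $\tfrac12u^+$ and $-\tfrac12\hbar\,\partial_1u^-$ have the form (16) with the same $\Phi$. The leading amplitude of the second carries an extra factor $p=\sqrt{2(V(z_0)-E)}$ at $(z_0,q)$.

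Insert these expressions in $\mathsf J_{nm}$. By (11), the rest of $\Sigma$ is negligible. The energies in the cluster may be replaced by a common value $E$, with an error $O(\hbar^\infty)e^{-K/\hbar}$. The exponent

$$
2D(z)-K+\Phi(z,x)+\Phi(z,x')
$$

is nonnegative, with a single nondegenerate zero at $(z_0,q,q)$. Laplace's method on $\Sigma$ therefore gives

$$
\mathsf J_{nm}=e^{-K/\hbar}\big[\langle u_n^+,\mathcal T_Eu_m^-\rangle+O(\hbar^\infty)\big],
$$

with a kernel of the form (6). Together with (12) and (13), this proves (5).

Property (b) identifies the leading part of this kernel. Let $Q(z,y)$ be the quadratic part of $S_{\tau_0}$ at $(z_0,q)$, for displacements $z$ along $\Sigma$ and $y\in Y$. It is positive definite by (a), (b) and the nondegeneracy of $D$ on $\Sigma$. Define

$$
\hat G(z,y)=(2\pi)^{-(d-1)/2}\,|\det\partial_z\partial_yQ|^{1/2}\,e^{-Q(z,y)},\qquad \hat W=\hat G^\dagger\hat G . \tag{17}
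$$

For variations at fixed $z_0$, energy conservation gives $p\,\delta p_1=-F\cdot\delta x$. The mixed Hessian of $S_{\tau_0}$ is therefore block triangular, and

$$
|\det\partial_z\partial_xS_{\tau_0}|=\frac{|F|}{p}\,|\det\partial_z\partial_yQ| .
$$

Variations with $\delta x\in Y$ keep the energy fixed, so $Q$ generates the transverse linearised map for half of the crossing. The other half is its mirror image run backwards. Hence $\hat W$ is the positive Gaussian operator that quantises $W$.

Rescale unitarily by $x=q+\epsilon X$. Then (6) becomes

$$
\mathcal T_E\sim\epsilon\big(\mathcal T^{(0)}+\epsilon\,\mathcal T^{(1)}+\cdots\big),
$$

where each kernel is a polynomial times a fixed Gaussian, and the expansion holds in the Schwartz topology. The constants multiplying $\hat W$ are $\hbar/2$ from $\mathsf J$, $4$ from the two parity factors, $p$ from the derivative, $|F|/p$ from the determinant, and one leftover factor $(2\pi\hbar)^{-1}$. Their product gives

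$$
\mathcal T^{(0)}\big|_{Y\times Y}=\frac{|F|}{\pi}\,\hat W . \tag{18}
$$

We can now sum over states. Since $\Delta E_n\ge0$, (5) shows that each $\Delta E_ne^{K(E_n)/\hbar}$ is $O(\hbar^{-\nu})$. The weights in (2) can then be treated as constant across a cluster, so

$$
f_\varphi(E)=\frac1\hbar\sum_{E_n\in I}\varphi(s_n)\,\langle u_n^+,\mathcal T_{E+\hbar s_n}u_n^+\rangle+O(\hbar^\infty),\qquad s_n=\frac{E_n^+-E}{\hbar}.
$$

Expand $\mathcal T_{E+\hbar s}$ in powers of $\hbar s$. Each energy derivative costs a factor $\epsilon^{-1}$, so the $k$th term has relative size $\epsilon^k$. It has a kernel of the same type, and it replaces $\hat\varphi$ by $(-i\partial_t)^k\hat\varphi$. The Taylor remainder is $O(\hbar^{-\nu}\epsilon^k)$, with $\nu$ independent of $k$. Because $\varphi$ decays rapidly, each sum can be extended over the whole even spectrum. It therefore suffices to expand

$$
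\frac1{2\pi\hbar}\int dt\,\hat\varphi(t)\operatorname{Tr}\big[\mathcal T\,(1+R)\,e^{-it(H-E)/\hbar}\big] \tag{19}
$$

for operators $\mathcal T$ of this type. The factor $1+R$ combines the even projector with the normalisation on $\Omega$.

At this stage the exponentially small factor has been removed, and ordinary wavepacket propagation applies [15]. Let $(x_t,p_t)$ be the real trajectory from $(q,0)$. In the frame that follows it, with $x=x_t+\epsilon X$ and $P=-i\partial_X$, the evolution is the phase $\exp(i\int p_t\cdot dx_t/\hbar)$ times the propagator generated by

$$
\tfrac12P^2+\epsilon^{-2}\big[V(x_t+\epsilon X)-V(x_t)-\epsilon X\cdot\nabla V(x_t)\big]. \tag{20}
$$

The propagator $\hat m_t$ of the quadratic part increases Schwartz seminorms at most exponentially in $|t|$. Duhamel's formula therefore expands the evolution of a Schwartz function to any order $k$, with Schwartz coefficients and an $L^2$ remainder $O(\epsilon^ke^{C_k|t|})$. This applies to the trace once the kernel of $\mathcal T$ is expanded in Hermite functions.

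Packets whose centres are more than $c\,\epsilon^{3/4}$ apart in phase space have overlap $O(\hbar^\infty)$. The term containing $R$ is thus negligible, since the trajectory stays in the left well. Because $F\ne0$, the only other contributions come from

$$
t=rT_0+\epsilon\theta,\qquad|\theta|\le\epsilon^{-1/4},
$$

with $r=0$ alone if the trajectory does not return. For such times,

$$
e^{-it(H-E)/\hbar}\sim e^{irS_0/\hbar}\,e^{-i\theta F\cdot X}\,\big(1+\epsilon\,\Pi_1+\epsilon^2\Pi_2+\cdots\big)\,\hat m_{T_0}^{\,r}. \tag{21}
$$

This follows from (20) and from $(H-E)/\epsilon=\epsilon^{-1}[V(q+\epsilon X)-E]+\tfrac12\epsilon P^2$. Each $\Pi_k$ is a polynomial in $(X,P,\theta)$ of degree at most $3k$ in $\theta$, so the expansion is asymptotic on the stated range. Every resulting trace decays rapidly in $\theta$. We may therefore expand $\hat\varphi(rT_0+\epsilon\theta)$ and integrate over all $\theta$.

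The factors of $\epsilon$ from $\mathcal T$ and from $dt$ cancel the $1/\hbar$ in (19). What remains is invariant under a simultaneous change of sign of $\epsilon$, $X$, $P$ and $\theta$, so odd powers of $\epsilon$ drop out. This proves an expansion of the form (3). Every coefficient is a finite sum of Gaussian integrals built from derivatives of $V$ along the two orbits.

All the estimates are uniform under the conditions stated after (3). For a periodic family, the distance of $(x_t,p_t)$ from $(q,0)$ is at least a constant times the distance of $t$ from $T_0\mathbb Z$. The only dependence on $L$ then comes from the factors $e^{C_k|t|}$ and from powers of $L$. This gives the stated remainder.

In the leading term, the integral over $\theta$ produces a delta function, and the coefficient of $e^{irS_0/\hbar}\hat\varphi(rT_0)$ is

$$
\operatorname{Tr}\big[\mathcal T^{(0)}\,\delta(F\cdot X)\,\hat m_{T_0}^{\,r}\big].
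$$

Energy conservation implies that $\hat m_{T_0}$ commutes with $F\cdot X$. It therefore acts separately on each plane $F\cdot X=\text{const}$. On the plane $Y$ it acts as a metaplectic operator for $M$. This defines $\hat M$, including its Maslov phase. The delta function restricts the trace to $Y$ and supplies a factor $1/|F|$. By (18), the coefficient is $\pi^{-1}\operatorname{Tr}(\hat W\hat M^r)$.

The operator $\hat W\hat M^r$ has a Gaussian kernel quantising $WM^r$ [16]. Its trace is a Gaussian integral whose square is $(-1)^{d-1}/\det(WM^r-\mathbb 1)$, which completes the proof of (3) and (4). Since $\hat W$ is positive and $\hat M$ is unitary, $|a_r|\le a_0$. No amplitude can diverge at a bifurcation of the real orbit.

It remains to derive the three consequences. Choose $\varphi\ge0$ with $\varphi(0)>0$, $\int\varphi=1$ and $L$ small. Then (3) gives $f_\varphi=a_0/\pi+O(\hbar)$ uniformly. All terms in (2) are nonnegative, so any window of length $\hbar$ carries a total weight $\sum\Delta E_ne^{K(E_n)/\hbar}=O(\hbar)$.

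Now integrate $f_\varphi$ from $E'$ to $E''$. Each level is counted with a factor that differs from the sharp cutoff by $O((1+\ell/\hbar)^{-k})$ for every $k$, where $\ell$ is its distance from the nearer endpoint. Summing over windows of length $\hbar$ bounds the total difference by $O(\hbar)$, which proves (7). The remainder cannot be improved in general. In a separable well, the one-dimensional splitting formula [2] shows that single terms of the sum are of order $\hbar$.

Since $a_0>0$, (7) shows that a window of length $\Lambda\hbar$ carries weight at least $\hbar$ once $\Lambda$ is large. At regular energies, the ordinary Weyl law with sharp remainder [12] allows only $O(\hbar^{1-d})$ doublets in such a window. This proves (8).

For (9), write $M^r$ as a dilation between two orthogonal symplectic matrices. The metaplectic operators of the orthogonal factors change Schwartz seminorms by bounded amounts. The dilation has matrix elements $O(\|M^r\|^{-1/2})$ between Schwartz functions. Instability therefore gives $|a_r|\le Ce^{-c|r|}$.

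Take the same $\varphi$, with $\hat\varphi$ supported in $[-1,1]$, and apply (3) to $\varphi(Ls)$ with $N=1$ and $E=E_n$. The Fourier transform of this function is $L^{-1}\hat\varphi(t/L)$. Keeping a single nonnegative term on the left gives

$$
\hbar^{-1}\Delta E_n\,e^{K(E_n)/\hbar}\,\varphi(0)\le\frac CL\sum_r|a_r|+C\hbar\,e^{CL}.
$$

The choice $L=\log(1/\hbar)/2C$ proves (9). The use of logarithmic times to gain such a factor goes back to Bérard [17], and the link between short-time recurrences and scar strength is familiar from the work of Kaplan and Heller [18].

Several questions lie beyond this analysis. We have given a construction of the coefficients $A_{rj}$, but not closed expressions for them. The estimates are not uniform as the energy approaches the bottom of the well or the top of the barrier. The trace formula is proved only up to a small multiple of the logarithmic time, so it does not reach the homoclinic contributions of [5] or resolve single levels. Equation (5), however, has no such restriction on resolution. It reduces the statistics of isolated splittings, to every order in $\hbar$, to those of eigenfunctions near one point of phase space, and so offers a starting point for a proof of the distributions proposed in [5].

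---

[1] S. C. Creagh and N. D. Whelan, Phys. Rev. Lett. **77**, 4975 (1996).

[2] W. H. Miller, J. Phys. Chem. **83**, 960 (1979).

[3] A. Auerbach and S. Kivelson, Nucl. Phys. B **257**, 799 (1985); M. Wilkinson and J. H. Hannay, Physica D **27**, 201 (1987).

[4] S. C. Creagh and N. D. Whelan, Ann. Phys. (N.Y.) **272**, 196 (1999).

[5] S. C. Creagh and N. D. Whelan, Phys. Rev. Lett. **82**, 5237 (1999) and **84**, 4084 (2000); W. E. Bies, L. Kaplan and E. J. Heller, arXiv:nlin/0007037; S. C. Creagh, S.-Y. Lee and N. D. Whelan, arXiv:nlin/0107006.

[6] A. Shudo, arXiv:2604.12926.

[7] *WKB corrections to the energy splitting in double well potentials*, arXiv:nlin/0003062; J. E. Lawrence, J. Dušek and J. O. Richardson, arXiv:2304.10963.

[8] B. Helffer and J. Sjöstrand, Commun. Partial Differ. Equ. **9**, 337 (1984); B. Simon, Ann. Math. **120**, 89 (1984); J. Shapiro, arXiv:2608.23342.

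[9] C. L. Fefferman, J. Shapiro and M. I. Weinstein, arXiv:2506.12650.

[10] A. Martinez, Bull. Soc. Math. France **116**, 199 (1988); for resonances, M. Dalla Venezia and A. Martinez, arXiv:1603.06791.

[11] T. Paul and A. Uribe, Commun. Math. Phys. **175**, 229 (1996).

[12] M. Dimassi and J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit* (Cambridge University Press, 1999).

[13] C. Herring, Rev. Mod. Phys. **34**, 631 (1962).

[14] M. Schilder, Trans. Amer. Math. Soc. **125**, 63 (1966).

[15] G. A. Hagedorn, Ann. Phys. (N.Y.) **135**, 58 (1981); M. Combescure and D. Robert, Asymptot. Anal. **14**, 377 (1997).

[16] G. B. Folland, *Harmonic Analysis in Phase Space* (Princeton University Press, 1989), Chaps. 4 and 5.

[17] P. Bérard, Math. Z. **155**, 249 (1977).

[18] L. Kaplan and E. J. Heller, Ann. Phys. (N.Y.) **264**, 171 (1998).
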